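\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sLap}{\mathscr{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\spt}{supp}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Wave equation for sub-Laplacians of higher step]{Wave equation for sub-Laplacians of higher step: sharp regularity bounds of non-Euclidean type}
\author{Claude}
\date{Autonomous unpublished manuscript}

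\begin{document}

\begin{abstract}
Let $\sLap$ be a sub-Laplacian on an $n$-dimensional Carnot group with an abelian normal subgroup of codimension one, such as the Engel group or any model filiform group. We determine, for all $p$ and up to the endpoint, how many derivatives the wave propagator of $\sLap$ loses on $L^p$. The loss is $(n-1)|1/p-1/2|$ in step two, and $(n-2/3)|1/p-1/2|$ in every higher step. In particular, the Euclidean estimates of Miyachi and Peral can fail where the Euclidean multiplier theorem holds, and they fail on every four-dimensional sub-Riemannian manifold of rank two. The additional loss is produced by the second-order term of the Bohr--Sommerfeld rule.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a Carnot group of topological dimension $n$, and let $\sLap=-\sum_j X_j^2$, where the left-invariant vector fields $X_j$ form an orthonormal basis of the first layer. The wave propagator $\cos(t\sqrt{\sLap})$ is bounded on $L^2(G)$, but it loses derivatives on $L^p(G)$ when $p\neq2$. We measure the loss by the exponents $\alpha$ such that
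\begin{equation}\label{eq:MP}
\|\chi(t\sqrt{\sLap}/\lambda)\cos(t\sqrt{\sLap})\|_{p\to p}\lesssim\lambda^\alpha
\end{equation}
for $t>0$ and $\lambda\ge1$, where $\chi\in C_c^\infty((0,\infty))$ is nonzero. By a dyadic decomposition, these exponents have the same infimum as those for which $(1+t^2\sLap)^{-\alpha/2}\cos(t\sqrt{\sLap})$ is bounded on $L^p(G)$.

On $\R^n$ this infimum is $(n-1)|1/p-1/2|$, by the work of Miyachi and Peral \cite{Mi,Pe}. For bounded times, the same is true of elliptic operators on compact manifolds \cite{SSS}. Martini, M\"uller and Nicolussi Golo \cite{MMN} proved that no bracket-generating sub-Laplacian does better: the estimate \eqref{eq:MP} forces $\alpha\ge(n-1)|1/p-1/2|$, and a multiplier theorem of Mihlin--H\"ormander type requires at least $n/2$ derivatives. Their argument takes place in a cone where $\sLap$ is elliptic. They asked whether these conditions are also essentially sufficient, which depends on what happens outside that cone.

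For the wave equation, the answer is known to be positive on Heisenberg groups \cite{MSt}, on groups of Heisenberg type \cite{MSe}, and on M\'etivier groups \cite{MM}. All of these have step two. Martini and M\"uller \cite[Section 1.1]{MM} put forward the conjecture that the Euclidean loss is the correct one, at least whenever the multiplier threshold is $n/2$. In higher step the multiplier threshold is known to be $n/2$ for Grushin operators in the plane \cite{DM} and, by a recent theorem of Han and Yang \cite{HY}, on the Engel group. To our knowledge, however, the wave exponent has not been determined for any sub-Laplacian of step greater than two. For $p=1$, the known results place it in $[3/2,2]$ on the Engel group. On a general Carnot group they place it in $[(n-1)/2,Q/2]$, where $Q$ is the homogeneous dimension \cite{Ch,MaMe}.

Our main result determines this exponent for a class of groups of arbitrary step. From step three on, it is not the Euclidean one.

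\begin{theorem}\label{thm:main}
Let $G$ be a nonabelian Carnot group of dimension $n$ whose Lie algebra contains an abelian ideal of codimension one, and let $\sLap$ be any sub-Laplacian on $G$ as above. Set
\[
\kappa=\begin{cases} n-1 &\text{if $G$ has step $2$,}\\ n-\frac23 &\text{if $G$ has step at least $3$.}\end{cases}
\]
Let $p\in[1,\infty]$ and let $\chi\in C_c^\infty((0,\infty))$ be nonzero.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha>\kappa|1/p-1/2|$, then \eqref{eq:MP} holds. It also holds with $\exp(\pm it\sqrt{\sLap})$ in place of $\cos(t\sqrt{\sLap})$.
\item If $\alpha<\kappa|1/p-1/2|$, then \eqref{eq:MP} fails.
\end{enumerate}
\end{theorem}

The basic examples are the model filiform groups, for which
\[
\sLap=-\partial_x^2-(\partial_{y_0}+x\partial_{y_1}+\dots+x^{n-2}\partial_{y_{n-2}})^2,
\]
the step is $n-1$, and $Q=1+n(n-1)/2$. The case $n=3$ is the Heisenberg group and the case $n=4$ is the Engel group. Thus the loss on $L^1$ for the Engel group is exactly $5/3$. Together with \cite{HY}, this disproves the conjecture mentioned above. In step two, part (ii) is contained in \cite{MMN}, while part (i) covers groups that are not M\'etivier groups.

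The lower bound is not confined to groups. On a manifold with a smooth positive measure, by a sub-Laplacian we mean a nonnegative self-adjoint extension of an operator given locally by $\sum_j v_j^*v_j$, where the $v_j$ are smooth bracket-generating vector fields.

\begin{theorem}\label{thm:manifold}
Let $\sLap$ be a sub-Laplacian on a manifold of dimension $n$. Assume that its nilpotent approximation at some point is one of the following:
\begin{enumerate}[label=(\alph*)]
\item an operator as in Theorem \ref{thm:main}, of step at least $3$;
\item the Martinet-type operator $-\partial_x^2-(\partial_y+x^k\partial_z)^2$, with $k\ge2$;
\item the Grushin operator $-\partial_x^2-x^{2k}\partial_y^2$, with $k\ge2$.
\end{enumerate}
If \eqref{eq:MP} holds for all small $t$ and all large $\lambda$, then $\alpha\ge(n-2/3)|1/p-1/2|$.
\end{theorem}

A bracket-generating distribution of rank two on a $4$-manifold has growth vector $(2,3,4)$ on a dense open set, and its nilpotent approximation there is the Engel group. So the Euclidean range fails for \emph{every} such distribution, whatever the metric and the measure. The same applies to Goursat distributions in dimension $n\geq4$, and to three-dimensional structures with a Martinet point. In case (c) all abnormal curves are constant, so the phenomenon is not due to abnormal geodesics.

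Let us explain where the exponent comes from. By scaling, we may work at unit frequency and at time $T=\lambda$. A partial Fourier transform and a dyadic decomposition reduce $\sLap$ to Schr\"odinger operators $-h^2\partial_x^2+V_\eta(x)$, where $V_\eta$ is a polynomial, $\eta\in\R^{n-1}$ is bounded, and $1/T\lesssim h\lesssim1$. The corresponding piece of the wave kernel has $L^2$ norm $h^{-1/2}$ and lives in a box of volume $T^{n-1}$. Its $L^1$ norm depends on the fraction of the box that it fills.

Up to time $T$, a geodesic crosses the potential well about $Th$ times. The wave front therefore has about $Th$ sheets, at distance $1/h$ from one another. If the sheets had bounded thickness, as geometric optics suggests, they would fill a fraction $h$ of the box, and the Euclidean bound $T^{(n-1)/2}$ would follow. However, the phase gained in one crossing is
\[
h^{-1}S+\pi/2+hS_2+\cdots,
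\]
where the action $S$ is homogeneous of degree $1$ in the frequency variables, while $S_2$ is homogeneous of degree $-1$. The latter term makes the position of a sheet depend on the frequency, and after $Th$ crossings the sheet has thickness $1+Th^2$. This leads to the $L^1$ norm
\[
T^{(n-1)/2}\min\{h^{-1},\,1+Th^2\}^{1/2}.
\]
The last factor is largest at $h=T^{-1/3}$, where it is about $T^{1/6}$. In step two the potential is quadratic and $S_2=0$.

For the lower bound we only need to work near one nondegenerate well. For the upper bound we must also deal with multiple wells and with turning points that coalesce to arbitrary order. We discard a small neighbourhood of the critical energies by an $L^2$ estimate, and construct a uniform WKB expansion elsewhere. We then bound the volume of the thickened fronts by an argument from o-minimal geometry, which needs no information on their singularities.

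Several ingredients have precedents. A dyadic localisation of the Fourier parameters, followed by semiclassical rescaling and comparison with a confined operator, is used on the Engel group in \cite{HY}. Poisson summation converts a sum over eigenmodes into a sum over reflections in the study of waves in convex domains \cite{ILLP}. The idea of pushing an oscillatory integral forward by its phase and then invoking o-minimality is due to Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}, who use it to obtain pointwise bounds.

We do not decide whether \eqref{eq:MP} holds at the endpoint $\alpha=\kappa|1/p-1/2|$, nor whether Theorem \ref{thm:manifold} is sharp for the operators (b) and (c).

\subsection*{Structure of the paper}
Section \ref{sec:definable} contains the estimate for the thickness of wave fronts. Section \ref{sec:schr} develops the one-dimensional semiclassical analysis. In Section \ref{sec:subl} we reduce our sub-Laplacians to Schr\"odinger operators and establish two properties of the resulting potentials. Theorems \ref{thm:main} and \ref{thm:manifold} are proved in Section \ref{sec:proof}.

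\subsection*{Notation}
Throughout, $\epsilon>0$ is small and fixed, and $T$ is large. We write $A\lessapprox B$ if $A\lesssim T^{C\epsilon}B$, with $C$ independent of $\epsilon$. A quantity is \emph{negligible} if it is $O(T^{-N})$ for any prescribed $N$. When asymptotic series are involved, they are truncated at an order $J$ chosen in terms of $N$ and $\epsilon$. In bounds of the form $T^C$, the exponent does not depend on $N$ or $J$.

The spectral variable $\tau$ ranges over a compact interval $\cI\subset(0,\infty)$. Unless otherwise stated, multipliers $F$ are smooth and supported in a fixed compact subset of the interior of $\cI$. We fix $\zeta\in C_c^\infty((-2,2))$, even, with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$.

\section{Oscillatory integrals with definable phase}\label{sec:definable}

\subsection{Definable functions}
By \emph{definable} we mean definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DMM,vdD}. Semialgebraic functions, the real exponential, and restrictions of real-analytic functions to compact semialgebraic subsets of their domains are definable. Definability is preserved by algebraic operations, composition, differentiation and definition by cases. We build $\zeta$ and all auxiliary cutoffs from $e^{-1/s}$, so that they are definable. We shall use two further facts.

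\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} If $f(v,\bp)$ is semialgebraic and integrable in $v$ for each $\bp$, then $\int f(v,\bp)\dd v$ is a definable function of $\bp$; see \cite[Theorem 1.3]{CM} and \cite{LR}.
\item\label{D2} Let $f:\R\times\R^k\to\R^l$ be definable and let $J\geq 1$. There is a definable family of finite sets $Z_\bp\subset\R$, of bounded cardinality, such that $f(\cdot,\bp)$ is $C^{J+1}$ off $Z_\bp$ and the derivatives of its components up to order $J+1$ have locally constant sign there \cite[Chapters 3 and 7]{vdD}.
\end{enumerate}
If $f$ in \ref{D2} is bounded, then
\begin{equation}\label{eq:tame}
|\partial_v^jf(v,\bp)|\lesssim\dist(v,Z_\bp)^{-j},\qquad j\le J.
\end{equation}
Indeed, the modulus of each component of $\partial_v^jf$ is monotone between consecutive points of $Z_\bp$. On one side of $v$ it is therefore at least its value at $v$, and a $j$th finite difference taken on that side gives \eqref{eq:tame}.

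\subsection{Thickness of wave fronts}

\begin{lemma}\label{lem:front}
Let $\Phi:\R^\nu\times\R^k\to\R$ and $f:\R^\nu\times\R^k\to\R^l$ be definable, with $f$ bounded. Let $1\le M\le T$, and let $A\in C^\infty(\R\times\R^l)$ be supported in $\cI\times\R^l$ and satisfy $|\partial^\beta A|\lesssim_\beta M^{|\beta|}$ for all $\beta$. Set
\[
I_\bp(t)=\int_{[0,1]^\nu}\int_\R e^{i\tau(t+\Phi(v,\bp))}A(\tau,f(v,\bp))\dd\tau\dd v.
\]
Then, for every $N$, and uniformly in $\bp$,
\[
|\{t\in\R:|I_\bp(t)|>T^{-N}\}|\lessapprox M.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:cubature}
\int_{[0,1]^\nu}A(\tau,f(v,\bp))\dd v=\sum_{\mathbf c\in\Gamma}A^\sharp(\tau,f^\sharp(\bp,\mathbf c))+O(T^{-N}).
\end{equation}
Here $\#\Gamma\lessapprox1$, the function $A^\sharp$ has the same properties as $A$, and $f^\sharp$ is a bounded definable map that depends only on $f$, $N$ and $\epsilon$.

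By iteration, it suffices to treat $\nu=1$. Ordering the points of $Z_\bp\cap[0,1]$, with repetitions, gives definable functions $0=v_0\le\dots\le v_r=1$ of $\bp$. By \eqref{eq:tame}, the maps $f_i(s,\bp)=f(v_{i-1}+s(v_i-v_{i-1}),\bp)$ satisfy $|\partial_s^jf_i|\lesssim\min\{s,1-s\}^{-j}$. Split $[T^{-N},1-T^{-N}]$ into $O(T^\epsilon\log T)$ intervals $[c,c+c']$ with $c'\le T^{-\epsilon}\min\{c,1-c\}$. For $z\in[0,1]$,
\[
f_i(c+c'z,\bp)=\sum_{j<J}a_jz^j+O(T^{-\epsilon J}),\qquad a_j=(c')^j\,\partial_s^jf_i(c,\bp)/j!.
\]
The $a_j$ are bounded definable functions of $(\bp,c,c')$ on the set where $0\leq c'\le\min\{c,1-c\}$. Up to $O(MT^{-\epsilon J})$, the contribution of this interval to the integral is
\[
c'(v_i-v_{i-1})\int_0^1A\Bigl(\tau,\sum_{j<J}a_jz^j\Bigr)\dd z.
\]
This has the required form, with $\mathbf c=(i,c,c')$, and \eqref{eq:cubature} follows.

Now put $L=MT^\epsilon$. Integration by parts in $\tau$ allows us to insert the factor $\zeta((t+\Phi)/L)$ in $I_\bp(t)$ with a negligible error. The resulting integral equals
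\[
-\iint g(\tau,s)\,\partial_s\bigl[e^{i\tau(t+s)}\zeta((t+s)/L)\bigr]\dd s\dd\tau,
\qquad g(\tau,s)=\int_{[0,1]^\nu}\mathbf 1_{\{\Phi\le s\}}A(\tau,f)\dd v.
\]
Regard $s$ as a further parameter and $\mathbf 1_{\{\Phi\le s\}}$ as a further component of $f$. By \eqref{eq:cubature}, with a larger $N$, we may replace $g$ with $\sum_{\mathbf c}A^\sharp(\tau,f^\sharp(s,\bp,\mathbf c))$. Let $Z$ be the union over $\mathbf c\in\Gamma$ of the finite sets that \ref{D2} associates with $f^\sharp(\cdot,\bp,\mathbf c)$. Then $\#Z\lessapprox1$.

If $\dist(-t,Z)\ge3L$, then by \eqref{eq:tame} the $j$th derivative in $s$ of each summand is $O((M/L)^j)$ on the domain of integration. Integration by parts in $s$ shows that $I_\bp(t)$ is negligible. The remaining $t$ form a set of measure at most $6L\,\#Z$.
\end{proof}

\section{Schr\"odinger operators with polynomial potential}\label{sec:schr}

Let $V\ge0$ be a polynomial and let $0<h\le1$. We write $H^\R$ for the operator $-h^2\partial_x^2+V$ on $\R$, and $H$ for its Dirichlet realisation on $[-1,1]$. Functions on $[-1,1]$ are extended by zero.

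\subsection{Two a priori estimates}
Since $|f(0)|^2\lesssim h^{-1}(\|f\|_2^2+\|hf'\|_2^2)$, we have
\begin{equation}\label{eq:delta}
\|(1+H)^{-1/2}\delta_0\|_2\lesssim h^{-1/2},
\end{equation}
and likewise for $H^\R$. Both operators also satisfy the Helffer--Sj\"ostrand formula \cite[Chapter 8]{DS}: for each $j\geq1$,
\begin{equation}\label{eq:HS}
F(\sqrt H)=\frac1\pi\int_{\mathbb C}\bar\partial\tilde F(z)\,(H-z)^{-1}\dd\Re z\dd\Im z,\qquad|\bar\partial\tilde F(z)|\lesssim\|F\|_{C^{j+1}}|\Im z|^j.
\end{equation}
Here $\tilde F$ is an extension of $F(\sqrt{\cdot})$, supported where $|\Im z|\le1$ and $\sqrt{\Re z}\in\spt F$.

\begin{lemma}\label{lem:confine}
Let $c>0$. Assume that $V\ge(\max\spt F)^2+c$ on two intervals of length $c$, one in $(-1,0)$ and one in $(0,1)$. Then, for every $N$,
\[
\|F(\sqrt{H^\R})\delta_0-F(\sqrt H)\delta_0\|_2\lesssim_{c,N}h^N\|F\|_{C^3}.
\]
\end{lemma}

\begin{proof}
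Let $u=(H^\R-z)^{-1}\delta_0$ with $z\in\spt\tilde F$, so that $\|u\|_2\lesssim h^{-1/2}|\Im z|^{-1}$. For a real cutoff $\rho$ supported in the two intervals,
\[
h^2\|(\rho u)'\|_2^2+\int(V-\Re z)|\rho u|^2=h^2\|\rho'u\|_2^2.
\]
By iteration, $u$ and $u'$ have $L^2$ norm $O(h^N\|u\|_2)$ on the middle thirds of the intervals. Choose $\rho_1\in C_c^\infty((-1,1))$ with $\rho_1(0)=1$ and with $\rho_1'$ supported in these middle thirds. Then $(-h^2\partial_x^2+V-z)(\rho_1u)=\delta_0+O(h^N\|u\|_2)$. Hence both $u$ and $(H-z)^{-1}\delta_0$ differ from $\rho_1u$ by $O(h^{N-1}|\Im z|^{-2})$ in $L^2$. Now apply \eqref{eq:HS}.
\end{proof}

In the rest of this section $V$ is nonconstant, its degree and coefficients are bounded, and
\begin{equation}\label{eq:regime}
\frac1{4T}\le h\le T^{-1/3},\qquad0<\theta\le1,\qquad\varrho:=h\theta^{-3/2}\le T^{-\epsilon}.
\end{equation}
All estimates are uniform in $V$, $h$ and $\theta$.

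\begin{lemma}\label{lem:window}
Let $E=O(1)$ and $\Delta=|E-V(0)|+\theta$. Then, for each fixed $C$,
\[
\|\mathbf 1_{[E-C\theta,E+C\theta]}(H)\delta_0\|_2^2\lesssim h^{-1}\theta\Delta^{-1/2}.
\]
\end{lemma}

\begin{proof}
By duality, it suffices to bound $|f(0)|^2$ when $\|f\|_2=1$ and the function $g=h^2f''+(E-V)f$ satisfies $\|g\|_2\lesssim\theta$. Let $B=[-c\Delta,c\Delta]$ with $c$ small. On $B$ we have $|E-V|\lesssim\Delta$. As $h\Delta^{-1/2}\le\theta\le\Delta$, the Sobolev inequalities at scale $h\Delta^{-1/2}$ give
\[
|f(0)|^2\lesssim h^{-1}\Delta^{1/2}\bigl(\|f\|_{L^2(B)}^2+\theta^2/\Delta^2\bigr),\qquad\|hf'\|_{L^2(B)}^2\lesssim\Delta.
\]
The first inequality settles the case $|E-V(0)|\le\theta$.

If $V(0)-E>\theta$, then $V-E\simeq\Delta$ on $2B$. Pair $g$ with $\rho^2f$, where $\rho$ is a cutoff adapted to $2B$. This gives $\Delta\|f\|_{L^2(B)}^2\lesssim h^2\Delta^{-2}+\theta\lesssim\theta$, and the first inequality again suffices.

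If $E-V(0)>\theta$, then $E-V\simeq\Delta$ on $B$. The function $e=(h^2|f'|^2+(E-V)|f|^2)^{1/2}$ satisfies $|e'|\lesssim e/\Delta+|g|/h$ there. Let $l=ch\Delta^{1/2}/\theta$, so that $l\le c\Delta$. Gronwall's inequality gives $e(0)\lesssim e(x)+l^{1/2}\theta/h$ for $|x|\le l$. Averaging in $x$, we obtain
\[
\Delta|f(0)|^2\lesssim e(0)^2\lesssim\Delta/l+l\theta^2/h^2\simeq\theta\Delta^{1/2}/h.\qedhere
\]
\end{proof}

\subsection{Uniform WKB solutions}\label{ss:wkb}
The following construction is classical. We go through it because we need uniformity as $\theta\to0$, as well as definability. Set $q=1-V/\tau^2$ and $\hbar=h/\tau$. The equation $-h^2u''+Vu=\tau^2u$ becomes
\begin{equation}\label{eq:ode}
\hbar^2u''+qu=0.
\end{equation}
Let $\cC(V)$ consist of $\pm1$ and of the complex zeros of $V'$. We call $\tau$ \emph{regular} if $|q|>\theta$ on $\cC(V)$. For such $\tau$, a \emph{well} is a component $[a,b]$ of $\{x\in[-1,1]:q(x)\ge0\}$. Each endpoint of a well is either one of the \emph{walls} $\pm1$ or a simple zero of $q$, called a \emph{turning point}.

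At a turning point $a$ we rescale by setting
\[
\ell=\theta/q'(a),\qquad x=a+\ell z,\qquad q_a(z)=q(a+\ell z)/\theta,\qquad\hbar_a=\hbar/(|\ell|\theta^{1/2}).
\]
Then \eqref{eq:ode} reads $\hbar_a^2\partial_z^2u+q_au=0$. The polynomial $q_a(z)=z+O(z^2)$ has no critical value in the unit disc. It therefore has a univalent inverse branch $g$ on that disc, with $g(0)=0$. By Koebe's theorem, $q_a$ is injective and $|q_a|<1$ on $\{|z|<1/4\}$. Since normalised univalent functions form a compact family, $q_a$ belongs to a fixed compact set of polynomials admitting such a branch.

The real interval $\{|z|<1/4\}$ contains neither wall, and the intervals attached to distinct turning points are disjoint. In particular $\theta\lesssim|\ell|\le4$ and $h\lesssim\hbar_a\lesssim\varrho$. Fix a small constant $r_0>0$. Put $a^*=a+\ell r_0$ if $a$ is a turning point and $a^*=a$ if $a$ is a wall, and define $b^*$ in the same way. The minimum of $q$ on $[a^*,b^*]$ is attained at an endpoint or at a critical point, so $q\gtrsim\theta$ on this interval.

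\smallskip\noindent\emph{Inside the well.}
The functions $w^{-1/2}\exp(\pm i\hbar^{-1}\int w)$ solve \eqref{eq:ode} when $w^2=q+\hbar^2w^{1/2}(w^{-1/2})''$. This equation has a formal solution $w=\sum_j\hbar^{2j}w_j$, with
\[
w_0=q^{1/2},\qquad w_1=\tfrac5{32}(q')^2q^{-5/2}-\tfrac18q''q^{-3/2}.
\]
By induction, $q^{j-1/2}w_j$ is a universal linear combination of products $\prod_\iota(q^{(d_\iota)}/q)$, where $d_\iota\ge1$ and $\sum_\iota d_\iota=2j$. Hence $|w_j|\lesssim(q+|q'|)q^{1/2-3j}$ for $j\ge1$. Since $q$ has boundedly many intervals of monotonicity, on $[a^*,b^*]$ we obtain
\begin{equation}\label{eq:wj}
\hbar^{2j}|w_j|\lesssim\varrho^{2j}q^{1/2},\qquad\hbar^{2j-1}\int_{a^*}^{b^*}|w_j|\lesssim\varrho^{2j-1}\qquad(j\geq1).
\end{equation}
From now on $w$ denotes the truncated series. The two functions above then solve \eqref{eq:ode} on $[a^*,b^*]$ up to a negligible error.

\smallskip\noindent\emph{Near a turning point.}
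Let $\phi(\xi)=\int_0^\xi g(s^2)\dd s$. For $|z|\le2r_0$ set
\begin{equation}\label{eq:airy}
U(z)=\hbar_a^{-1/2}\int e^{i(z\xi-\phi(\xi))/\hbar_a}\sum_{j\le J}\hbar_a^j\,\beta_j(\xi)\,\zeta(4\xi)\dd\xi.
\end{equation}
The operator $\hbar_a^2\partial_z^2+q_a$ acts on the amplitude as
\[
q_a(\phi'+i\hbar_a\partial_\xi)-\xi^2=i\hbar_a\bigl(q_a'(\phi')\partial_\xi+\tfrac12q_a''(\phi')\phi''\bigr)+O(\hbar_a^2).
\]
Since $q_a'(\phi')>0$, the resulting transport equations are nonsingular. We solve them with $\beta_0=q_a'(\phi')^{-1/2}$ and with $\beta_j(0)=0$ for $j\ge1$. The functions $\phi$ and $\beta_j$ are analytic in $\xi$ and in the coefficients of $q_a$, on a neighbourhood of the relevant compact set. Moreover $\beta_j(-\xi)=\overline{\beta_j(\xi)}$, so $U$ is real.

The critical points of the phase in \eqref{eq:airy} are $\xi=\pm q_a(z)^{1/2}$, and they stay away from the support of $\zeta'(4\,\cdot)$. Thus $U$ solves \eqref{eq:ode} up to a negligible error, and $U$ is negligible for $z\le-r_0$. For $r_0\le z\le2r_0$, stationary phase \cite[Theorem 7.7.5]{Ho} gives two complex conjugate formal WKB solutions, with leading terms
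\[
\sqrt\pi\,q_a^{-1/4}\exp\Bigl(\pm i\Bigl(\hbar_a^{-1}\int_0^zq_a^{1/2}-\frac\pi4\Bigr)\Bigr).
\]
A formal WKB solution with a given phase is unique up to a factor that is a power series in $\hbar_a$. Also, $\theta^{-1/2}w$ is the series attached to $(q_a,\hbar_a)$. Consequently, after division by a constant $2\sqrt\pi\,\theta^{1/4}\exp(\sum_{j=1}^Jc_j'\hbar_a^j)$, the function $U$ agrees for $r_0\le z\le2r_0$ with $w^{-1/2}\sin\Theta_a$ up to a negligible error, where
\begin{equation}\label{eq:Thetaa}
\Theta_a(x)=\frac1\hbar\int_a^xq^{1/2}+\frac\pi4+\frac1\hbar\int_{a^*}^x(w-q^{1/2})+\sum_{j=1}^Jc_j\hbar_a^j.
\end{equation}
Here $c_j$ and $c_j'$ are real-valued analytic functions of $q_a$.

\smallskip\noindent\emph{Gluing.}
Using cutoffs in $z$, we join the function $0$ (for $z\le-2r_0$), the normalised $U$ (for $|z|\le r_0$) and $w^{-1/2}\sin\Theta_a$ (for $z\ge2r_0$). This produces an approximate solution $u_a$ of \eqref{eq:ode} on $[-1,b^*]$. If $a$ is a wall, we take instead $\Theta_a=\hbar^{-1}\int_a^xw$ and $u_a=w^{-1/2}\sin\Theta_a$. In both cases $u_a(-1)=0$. Define $\Theta_b$ and $u_b$ symmetrically, with integrals running from $x$ towards $b$. Then $\Theta=\Theta_a+\Theta_b$ does not depend on $x$, and on the middle third of the well
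\begin{equation}\label{eq:wronskian}
u_a'u_b-u_au_b'=\hbar^{-1}\sin\Theta.
\end{equation}
Let $\rho$ be a fixed smooth function of $(x-a)/(b-a)$ that passes from $1$ to $0$ within the middle third, and put
\[
\psi=\rho\,u_a-(1-\rho)(\cos\Theta)\,u_b.
\]
The supports of the functions $\psi$ of distinct wells are at distance $\gtrsim\theta$. All the errors above remain negligible after boundedly many differentiations in $x$ or $\tau$, since each costs at most a factor $T^C$.

In the next statement, a dot denotes $\partial_\tau$ for fixed $V$.

\begin{lemma}\label{lem:wkb}
Let $\tau$ be regular, let $[a,b]$ be a well, and let $\Lambda=\int_a^bq^{-1/2}$.
\begin{enumerate}[label=(\roman*)]
\item We have $\theta^{1/2}\lesssim\Lambda\lesssim\theta^{-1/2}$, and $\Lambda\gtrsim1$ if $0\in\spt\psi$. Moreover, for $j\ge0$,
\[
\dot\Theta\simeq\Lambda/h,\qquad|\partial_\tau^j\dot\Theta|\lesssim\theta^{-j}\Lambda/h,\qquad|\partial_\tau^j\psi|\lesssim T^C(\Lambda/h)^j.
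\]
\item If $\Theta\in\pi\Z$, then $(H-\tau^2)\psi$ and $\|\psi\|_2^2-h\dot\Theta/2$ are negligible.
\item Regard $\tau$ and the coefficients of $q$ as independent variables. Then
\[
\Theta=\tau\Theta_{-1}+\Theta_0+\sum_{j=1}^{2J}\tau^{-j}\Theta_j,\qquad\Theta_0\in\{0,\tfrac\pi4,\tfrac\pi2\},\qquad|\Theta_j|\lesssim\varrho\quad(j\ge1),
\]
where the coefficients are definable functions of $(q,h,\theta)$. Moreover $\psi(x)$ is a sum of $O(1)$ terms $T^C\int_{-1}^1e^{i\tau\Phi}A(\tau,f)\dd\xi$, where $A$ is a fixed smooth function, $\Phi$ and $f$ are definable functions of $(\xi,x,q,h,\theta,T)$, $\Phi$ is real, and $f$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $a$ is a turning point, then $\int_a^{a^*}q^{-1/2}\simeq|\ell|\theta^{-1/2}$. Together with $\theta\lesssim q\le1$ on $[a^*,b^*]$, this gives the first bounds for $\Lambda$. If both endpoints are turning points, then $q\lesssim(b-a)^2$ on the well, so $\Lambda\gtrsim1$. If one endpoint is a wall and $0\in\spt\psi$, then $\Lambda\ge b-a\ge1/2$.

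At a turning point one computes
\[
\theta\dot a=-2\ell/\tau,\qquad\theta\dot\ell/\ell=2(q_a''(0)+\theta)/\tau.
\]
It follows that all iterates of $\theta\partial_\tau$, applied to $\log|\ell|$, to the coefficients of $q_a$, or to $z$ in the range $|z|\le2r_0$, are bounded. The same holds for $\log q$ on $[a^*,b^*]$. The derivative of the first term of \eqref{eq:Thetaa} is $h^{-1}\int_a^xq^{-1/2}$. Splitting this integral at $a^*$, and using the variable $z$ on $[a,a^*]$, we see that it remains $O(\Lambda/h)$ under iterates of $\theta\partial_\tau$. By \eqref{eq:wj}, the last two terms of \eqref{eq:Thetaa} remain $O(\varrho)$.

Since $\Lambda/h\gtrsim1/(\varrho\theta)$, the estimates for $\Theta$ follow. In \eqref{eq:airy}, each derivative in $\tau$ costs $1/(\hbar_a\theta)\lesssim\Lambda/h$, which gives the estimate for $\psi$.

(ii) If $\Theta\in\pi\Z$, then $u_b=-(\cos\Theta)u_a$ on the middle third, so $\psi$ is an approximate solution. For $u=u_a$ and $u=u_b$, differentiation of the equation gives $h^2(u'\dot u-u\dot u')'=2\tau u^2$, up to a negligible error. Integrate from $-1$ and from $1$, respectively, to the midpoint of the well. By \eqref{eq:wronskian}, again up to a negligible error,
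\[
2\tau\|\psi\|_2^2=h^2\cos\Theta\;\partial_\tau(u_a'u_b-u_au_b')=h\tau\dot\Theta.
\]

(iii) For fixed $q$, the variable $\tau$ enters only through $\hbar$ and $\hbar_a$, which are semialgebraic multiples of $1/\tau$. The quantities $a,b,\ell,q_a$ are semialgebraic. The integrals of the $w_j$ are definable by \ref{D1}, and $\phi,\beta_j,c_j,c_j'$ are restricted analytic functions. The assertion now follows from \eqref{eq:wj}, \eqref{eq:airy} and \eqref{eq:Thetaa}, on writing sines and cosines as exponentials. The terms of the phases that are linear in $\tau$ make up $\tau\Phi$. All other terms have bounded coefficients and are placed in $A$.
\end{proof}

For the lower bound we need one more coefficient of $\Theta$. The formula goes back to Dunham \cite{Du}; see also \cite{CdV}.

\begin{lemma}\label{lem:dunham}
Assume that $\theta$ is fixed and that $a,b$ are turning points. Then $h\Theta$ is a polynomial in $h$ whose coefficients are smooth in $(\tau,V)$, and $h\Theta=S+\pi h/2+h^2S_2+O(h^3)$, where
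\begin{equation}\label{eq:SS2}
S=\int_a^b(E-V)^{1/2}\dd x,\qquad S_2=-\frac1{24}\,\partial_E^2\int_a^b\frac{(V')^2}{(E-V)^{1/2}}\dd x,\qquad E=\tau^2.
\end{equation}
\end{lemma}

\begin{proof}
Only the value of $S_2$ needs justification. The stationary phase expansion of \eqref{eq:airy} at a critical point $\xi$, divided by its leading term, is $1+\hbar_a\gamma(\xi)+\cdots$. Here $\gamma$ is meromorphic near $0$, and $\gamma(-\xi)=\overline{\gamma(\xi)}$ for real $\xi$. So $\Im\gamma$ is odd, and its expansion in $z$ contains only powers with exponents in $\frac12+\Z$. The coefficient of $\hbar$ in $\Theta_a$ is therefore the primitive of $w_1$ without constant term, that is, the Hadamard finite part of $\int_a^xw_1$. An integration by parts shows that the finite part of $\int_a^bw_1$ equals that of $-\frac1{32}\int_a^b(q')^2q^{-5/2}$. This gives \eqref{eq:SS2}.
\end{proof}

\subsection{Expansion in reflected waves}
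Consider all pairs consisting of a value $\tau_j\in\cI$ for which $|q|\ge3\theta/2$ on $\cC(V)$, and of a well for which $\Theta(\tau_j)\in\pi\Z$. There are $O(T^C)$ such pairs. We call $\Psi_j=(h\dot\Theta/2)^{-1/2}\psi$ the corresponding \emph{quasimodes}.

\begin{proposition}\label{prp:expansion}
Assume that $|F^{(j)}|\lesssim_jT^j$ for all $j$, and that $|q|\ge2\theta$ on $\cC(V)$ whenever $\tau\in\spt F$. Then, up to errors that are negligible in $L^2$,
\begin{align}
F(\sqrt H)\delta_0&=\sum_jF(\tau_j)\Psi_j(0)\Psi_j\label{eq:modes}\\
&=\frac2{\pi h}\sum_{|k|\le T^{1+\epsilon}h}\int F(\tau)\,e^{2ik\Theta}\,\psi(0)\,\psi\dd\tau.\label{eq:poisson}
\end{align}
In the last integral, $\Theta$ and $\psi$ refer to the unique well with $0\in\spt\psi$. The integrand is zero if there is no such well.
\end{proposition}

\begin{proof}
The quasimodes are orthonormal up to negligible errors. Their normalisation follows from Lemma \ref{lem:wkb}(ii), and so does their orthogonality when $|\tau_i-\tau_j|\ge h^2$. If $|\tau_i-\tau_j|<h^2$, then all intermediate values of $\tau$ are regular, and each $\Theta$ varies by less than $\pi$ between $\tau_i$ and $\tau_j$. So distinct quasimodes belong to distinct wells. The supports move by $O(h^2/\theta)=o(\theta)$, and hence they are disjoint.

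Let $f$ be a normalised real eigenfunction of $H$ with eigenvalue $\sigma^2$, where $\sigma\in\spt F$. We claim that, up to a negligible error in the supremum norm, $f$ is a linear combination of quasimodes with coefficients $O(T^C)$.

Fix a well for $\tau=\sigma$, with midpoint $x_*$. The Wronskian of $f$ and $u_a$ vanishes at $-1$ and has negligible derivative, so it is negligible at $x_*$. The same holds for $f$ and $u_b$. Now $\|f\|_{C^1}\lesssim T^C$, and the length of $(u_a,u_a')(x_*)$ lies between $T^{-C}$ and $T^C$. Hence $(f,f')(x_*)$ equals $\beta(u_a,u_a')(x_*)$ up to a negligible error, for some $\beta=O(T^C)$. By \eqref{eq:wronskian}, $\beta\sin\Theta(\sigma)$ is negligible. So either $\beta$ is negligible, or this well carries a quasimode with $\tau_j-\sigma$ negligible.

Subtracting from $f$ a multiple of at most one quasimode per well, we obtain a function $v$ with the following properties: $v(\pm1)=0$, the function $g=\hbar^2v''+qv$ (with $\tau=\sigma$) is negligible, and the Cauchy data of $v$ at the midpoint of each well are negligible. On a well, the function $e=(\hbar^2(v')^2+(q+\hbar^2)v^2)^{1/2}$ satisfies
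\[
|e'|\le\Bigl(1+\frac{|q'|}{q+\hbar^2}\Bigr)e+\frac{|g|}\hbar.
\]
The coefficient of $e$ has integral $O(\log T)$, so $v$ is negligible on every well. On each remaining interval $q<0$, and the maximum principle bounds $|v|$ by its boundary values plus $O(\hbar^{-2}\|g\|_\infty)$. This proves the claim.

The measure $\mu=\delta_0-\sum_j\Psi_j(0)\Psi_j$ pairs negligibly with each quasimode, hence with each eigenfunction $f$ as above. There are $O(1/h)$ such eigenfunctions, so $F(\sqrt H)\mu$ is negligible. By the spectral theorem, $F(\sqrt H)\Psi_j-F(\tau_j)\Psi_j$ is negligible too. This proves \eqref{eq:modes}.

Finally, follow one well over an interval of regular values of $\tau$, and use $\Theta$ as the variable. The contribution of this well to \eqref{eq:modes} is the sum over $\Theta\in\pi\Z$ of
\[
R(\Theta)=2F(\tau)\psi(0)\psi(x)/(h\dot\Theta).
\]
By Poisson summation, it equals $\pi^{-1}\sum_k\int R(\Theta)e^{2ik\Theta}\dd\Theta$. On the support of $R$ we have $\Lambda\gtrsim1$, so Lemma \ref{lem:wkb}(i) gives $|R^{(j)}|\lesssim T^C(Th)^j$. The terms with $|k|>T^{1+\epsilon}h$ therefore have negligible sum, and \eqref{eq:poisson} follows.
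\end{proof}

\section{Sub-Laplacians and their potentials}\label{sec:subl}

\subsection{Coordinates and functional calculus}
Let $G$ be as in Theorem \ref{thm:main}, and let $\mathfrak a$ be the abelian ideal. Having codimension one, $\mathfrak a$ contains all layers but the first. Choose an orthonormal basis $X,Y_1,\dots,Y_r$ of the first layer, with $Y_i\in\mathfrak a$, such that the $Y_i$ are adapted to the flag of kernels of the powers of $\operatorname{ad}X$. The nonzero vectors $Y_{ij}=(\operatorname{ad}X)^jY_i/j!$, say for $0\le j\le k_i$, form a basis of $\mathfrak a$. We order them so that $k_1=\max_ik_i$. Then $G$ has step $k_1+1$. In the coordinates $\exp(\sum y_{ij}Y_{ij})\exp(xX)$, we have $\sLap=\sLap_1$, where
\begin{equation}\label{eq:Lh}
\sLap_h=-h^2\partial_x^2-\sum_i\Bigl(\sum_jx^j\partial_{y_{ij}}\Bigr)^2\qquad\text{on }\R\times\R^m,\quad m=n-1.
\end{equation}
The operators (b) and (c) of Theorem \ref{thm:manifold} have the same form, with $r=1$ and with $j$ restricted to $\{0,k\}$ and $\{k\}$ respectively.

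The Fourier transform in $y$ turns $\sLap_h$ into the operators $H^\R=H_\eta^\R$ of Section \ref{sec:schr}, with potentials
\[
V_\eta=\sum_iP_i^2,\qquad P_i(x)=\sum_j\eta_{ij}x^j,\qquad\eta\in\R^m.
\]
The map $(x,y_{ij})\mapsto(hx,h^jy_{ij})$ conjugates $\sLap$ to $\sLap_h$, and $\sLap$ is homogeneous under the dilations $(sx,s^{j+1}y_{ij})$. Thus $\|F(s\sqrt{\sLap_h})\|_{p\to p}$ does not depend on $s,h>0$. Since $\sLap$ is real and self-adjoint, this norm is also unchanged when $p$ is replaced by $p'$.

On a group, $\|F(\sqrt\sLap)\|_{1\to1}=\|\cK_F\|_1$, where $\cK_F=F(\sqrt\sLap)\delta_0$. By Hulanicki's theorem \cite{Hu} and the closed graph theorem, each Schwartz seminorm of $\cK_F$ is bounded by some $C^N$ norm of $F$. The kernels for the operators (b) and (c) are obtained from those on a filiform group by integrating out the missing variables. So in all cases there is an $N_0$ such that
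\begin{equation}\label{eq:hul}
\|F(\sqrt\sLap)\|_{p\to p}\lesssim\|F\|_{C^{N_0}},\qquad1\le p\le\infty.
\end{equation}

\subsection{Critical energies}
The next lemma controls the average of the bound in Lemma \ref{lem:window}. Its proof uses the invariance of our family of potentials under translations in $x$.

\begin{lemma}\label{lem:average}
For a group as in Theorem \ref{thm:main}, a bounded set $B\subset\R^m$ and $0<\theta\le1$,
\[
\int_B\sum_{c\in\cC(V_\eta)}\bigl(|V_\eta(c)-V_\eta(0)|+\theta\bigr)^{-1/2}\dd\eta\lesssim\log^2(2/\theta).
\]
\end{lemma}

\begin{proof}
Let $R$ be a real polynomial of bounded degree in one variable. Then
\begin{equation}\label{eq:amgm}
\frac1{(|R|+\theta)^{1/2}}\le\frac{|R'|+\theta}{|R|+\theta}+\frac1{|R'|+\theta}.
\end{equation}
If $R$ has bounded coefficients, the first term on the right has integral $O(\log(2/\theta))$ over a bounded interval, by piecewise monotonicity. For $c=\pm1$, we apply this to $V_\eta(c)-V_\eta(0)$ as a function of $\eta_{11}$. This is a monic quadratic polynomial, so the second term has integral $O(\log(2/\theta))$ as well.

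Consider next the zeros of $V_\eta'$. Translation of the $P_i$ by $x\in[-1,1]$ is a linear map of $\eta$ with determinant $1$ and bounded norm, and it preserves the critical values of $V_\eta$. After enlarging $B$, we may therefore replace $V_\eta(0)$ with $V_\eta(x)$ and average in $x$. Apply \eqref{eq:amgm} to $R(x)=V_\eta(x)-\Re V_\eta(c)$, and undo the translation in the second term. It remains to integrate $(|V_\eta'(0)|+\theta)^{-1}$ over a bounded set of $\eta$. Since $V_\eta'(0)=2\sum_{i:\,k_i\geq1}\eta_{i0}\eta_{i1}$, integration in $\eta_{10}$ and then in $\eta_{11}$ gives $O(\log^2(2/\theta))$.
\end{proof}

\subsection{A nondegenerate well}
Suppose that $V_{\eta_*}<1$ on a bounded interval $(a,b)$, while $V_{\eta_*}=1$ and $V_{\eta_*}'\neq0$ at $a$ and $b$. This well persists for $(\tau,\eta)$ in a conic neighbourhood of $(1,\eta_*)$. There \eqref{eq:SS2} defines smooth functions $S(\tau,\eta)$ and $S_2(\tau,\eta)$, homogeneous of degrees $1$ and $-1$.

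\begin{lemma}\label{lem:nondeg}
For each of the operators (a), (b), (c) of Theorem \ref{thm:manifold}, one can choose $\eta_*$ and the well so that
\[
\det\partial_\eta^2S(1,\eta_*)\neq0,\qquad S_2(1,\eta_*)\neq0.
\]
\end{lemma}

\begin{proof}
If $V=P^2$ and $P'=R(P)>0$ on the well, then
\[
\int_a^b\frac{(V')^2}{(E-V)^{1/2}}\dd x=4E\int_{-1}^1\frac{v^2R(v\sqrt E)}{(1-v^2)^{1/2}}\dd v.
\]
Suppose that
\begin{equation}\label{eq:binomial}
R(u)=c(1+\beta u)^\gamma,\qquad c>0,\quad\beta,\gamma\in(0,1).
\end{equation}
Then the right-hand side is a power series in $E$ whose coefficients of degree at least $2$ are all negative. Hence $S_2\neq0$ at $E=1$.

(a) Here $k_1\ge2$. Take $P_1=x+\beta x^2/4$, with $\beta>0$ small, and $P_i=0$ for $i\geq2$. Consider the well containing $0$. As $P_1'=(1+\beta P_1)^{1/2}$, condition \eqref{eq:binomial} holds. By continuity, it suffices to check that the Hessian is nondegenerate for $\beta=0$.

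Since $S$ is even in each $P_i$, the Hessian is block diagonal. For $i\ge2$ the block is the definite form $B\mapsto-\int_{-1}^1B^2(1-x^2)^{-1/2}\dd x$. As for $i=1$, the inverse of $u=x+sB(x)$ is $x(u)=u-sB(u)+\frac12s^2(B^2)'(u)+O(s^3)$, and $S=\int_{-1}^1u(1-u^2)^{-1/2}x(u)\dd u$. So the block is the quadratic form
\[
B\longmapsto\int_{-1}^1\frac{u\,(B^2)'(u)}{(1-u^2)^{1/2}}\dd u,\qquad\deg B\le k_1.
\]
For the Chebyshev polynomials $\mathsf T_j$, the integral $\int_{-1}^1u\,\mathsf T_j'(u)(1-u^2)^{-1/2}\dd u$ is $\pi j$ if $j$ is even and $0$ if $j$ is odd. Also $2\mathsf T_i\mathsf T_j=\mathsf T_{i+j}+\mathsf T_{|i-j|}$. The matrix of the form in this basis therefore has entries $\pi\max\{i,j\}$ when $i\equiv j\pmod2$, and $0$ otherwise. For $j_1<\dots<j_l$, subtraction of consecutive rows gives
\[
\det(\max\{j_\mu,j_\nu\})_{\mu,\nu}=j_l\prod_{\mu<l}(j_\mu-j_{\mu+1}).
\]
Since $k_1\ge2$, this is nonzero for both the even and the odd indices.

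(b) Take $P=\beta_1x^k-\beta_0$ with $\beta_1>0$ and $\beta_0>1$, and the well in $\{x>0\}$. Then $R(u)=k\beta_1^{1/k}(\beta_0+u)^{1-1/k}$ satisfies \eqref{eq:binomial}. Moreover $S=\int_{-1}^1(1-u^2)^{1/2}R(u)^{-1}\dd u$. The function $-\log R(u)$ has positive definite Hessian in $(\beta_0,\beta_1)$, hence so do $R(u)^{-1}$ and $S$.

(c) Here $S(1,\eta)$ is a positive multiple of $|\eta|^{-1/k}$. The integral defining $S_2$ is a positive multiple of $E^{3/2-1/(2k)}$, and this exponent lies in $(1,2)$ when $k\ge2$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Frequency decomposition}
Let $G$ be as in Theorem \ref{thm:main}. Let $\chi_1$ be a cutoff that equals $1$ on $[1/2,1]\cdot\spt\chi$, and put $F_t(\tau)=\chi_1(\tau)e^{it\tau}$. By homogeneity and \eqref{eq:hul}, for $t\in[T,2T]$,
\[
\|\chi(\sqrt\sLap)e^{iT\sqrt\sLap}\|_{1\to1}=\|\chi(t\sqrt\sLap/T)e^{it\sqrt\sLap}\|_{1\to1}\lesssim\|\cK_{F_t}\|_1.
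\]
In view of complex conjugation, interpolation with $L^2$ and duality, Theorem \ref{thm:main}(i) is thus a consequence of
\begin{equation}\label{eq:goal}
\int_T^{2T}\|\cK_{F_t}\|_1\dd t\lessapprox T^{1+\kappa/2}.
\end{equation}
The Schwartz seminorms of $\cK_{F_t}$ grow polynomially in $T$, so the $L^1$ norm of $\cK_{F_t}$ outside a ball of radius $T^C$ is $O(1)$. We restrict the integration to this ball. There we may discard any term that is negligible in $L^2$.

Consider the positive definite quadratic forms $\cN_h(\eta)=A_0^{-1}\int_{-1}^1V_\eta(x/h)\dd x$, where $A_0$ is a large constant. Note that $\cN_h\simeq\cN_{2h}$. Let $h_j=2^j/(4T)$ for $0\le j\le j_*$, where $h_{j_*}\simeq T^{-\epsilon}$. We decompose $\cK_{F_t}$ by means of the following Fourier multipliers in $y$:
\[
\zeta(\cN_{h_0}),\qquad\zeta(\cN_{h_j})-\zeta(\cN_{h_{j-1}})\quad(1\le j\le j_*),\qquad(1-\zeta(\cN_{h_{j_*}}))\,\zeta(T^{-\epsilon}\cN_1).
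\]
The remainder is supported where $\cN_1\ge T^\epsilon$. It is negligible in $L^2$, because $\cK_{\chi_1}$ is a Schwartz function and $e^{it\sqrt\sLap}$ is a unitary operator commuting with translations in $y$.

In these pieces we conjugate $\sLap$ to $\sLap_h$, with $h=h_0$, $h=h_j$ and $h=h_{j_*}$ respectively. This preserves $L^1$ norms. We are left with $O(\log T)$ functions of the form
\begin{equation}\label{eq:piece}
W(t,x,y)=\int_{\R^m}e^{i\eta\cdot y}\varphi(\eta)\,\bigl[F_t\bigl(\sqrt{H_\eta^\R}\bigr)\delta_0\bigr](x)\dd\eta.
\end{equation}
For the last piece, $\varphi$ has bounded derivatives and is supported where $|\eta|\lessapprox1$. For the others, $\varphi$ is one of two fixed test functions. Except for the first piece, $\int_{-1}^1V_\eta\gtrsim A_0$ on $\spt\varphi$.

\begin{lemma}\label{lem:box}
Replacing $H_\eta^\R$ with its Dirichlet realisation $H_\eta$ changes $W(t,\cdot)$ by a negligible amount in $L^2$. Moreover, for $t\in[T,2T]$, the function $W$ is negligible in $L^2$ outside a set
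\[
\cB=[T,2T]\times[-1,1]\times\{|y|\le T^{1+C\epsilon}\},
\]
and $\|W\|_{L^2(\cB)}^2\lessapprox T/h$.
\end{lemma}

\begin{proof}
Suppose that $\int_{-1}^1V_\eta\gtrsim A_0$. By the equivalence of norms on polynomials of bounded degree, $V_\eta\gtrsim A_0$ on subintervals of fixed length of $(-1,0)$ and of $(0,1)$. So Lemma \ref{lem:confine} applies if $A_0$ is large, and its bound is negligible because $h\lesssim T^{-\epsilon}$.

For the first piece, $h=1/(4T)$. Waves travel with speed $h$, so those issuing from $0$ do not reach $\pm1$ before time $4T$. The even extension of $F_t$ differs from a function with Fourier support in $[-3T,3T]$ by a function with negligible Schwartz seminorms. Together with \eqref{eq:delta}, this proves the first assertion in this case too.

On $[-1,1]$ the derivatives of $V_\eta$ in $\eta$ are $O(1+|\eta|)$. Differentiating the resolvent in \eqref{eq:HS}, we obtain
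\[
\|\partial_\eta^\beta F_t(\sqrt{H_\eta})\delta_0\|_2\lesssim h^{-1/2}(1+|\eta|)^{|\beta|}T^{|\beta|+2}.
\]
The remaining assertions follow from this, \eqref{eq:delta} and Plancherel's theorem.
\end{proof}

Since $|\cB|\lessapprox T^{1+m}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:trivial}
\|W\|_{L^1(\cB)}\lessapprox T^{1+m/2}h^{-1/2}.
\end{equation}
More generally, suppose that $\tilde W$ obeys the same $L^2$ bound as $W$ and that, for each $(x,y)$, it is negligible outside a set of times of measure $\lessapprox\theta T$. Then
\begin{equation}\label{eq:thin}
\|\tilde W\|_{L^1(\cB)}\lessapprox T^{1+m/2}(\theta/h)^{1/2}.
\end{equation}

\subsection{Upper bounds}

\begin{proof}[Proof of Theorem \ref{thm:main}(i) in step at least three]
To obtain \eqref{eq:goal} we must show that $\|W\|_{L^1(\cB)}\lessapprox T^{1+m/2+1/6}$. By \eqref{eq:trivial}, we may assume that $h\le T^{-1/3-\epsilon}$. Set
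\[
\theta=hT^{1/3+\epsilon},\qquad K=T^{1+\epsilon}h.
\]
Then $\varrho=(Th)^{-1/2}T^{-3\epsilon/2}$. So \eqref{eq:regime} holds, and
\begin{equation}\label{eq:Krho}
K\varrho\le(Th)^{1/2}\le T^{1/3}.
\end{equation}
Ignoring the null set where $V_\omega$ is constant, introduce the definable function
\[
\gamma(\omega)=\prod_{c\in\cC(V_\omega)}\Bigl(1-\zeta\Bigl(\frac{|1-V_\omega(c)|^2}{4\theta^2}\Bigr)\Bigr).
\]
Use $H_\eta$ in \eqref{eq:piece}, and split $W=W_{\mathrm{reg}}+W_{\mathrm{crit}}$ according to
\[
F_t(\tau)=F_t(\tau)\gamma(\eta/\tau)+F_t(\tau)(1-\gamma(\eta/\tau)).
\]

The second multiplier vanishes unless $|\tau^2-V_\eta(c)|\lesssim\theta$ for some $c\in\cC(V_\eta)$. By Lemmas \ref{lem:window} and \ref{lem:average}, $\|W_{\mathrm{crit}}\|_{L^2(\cB)}^2\lessapprox T\theta/h$. Hence
\[
\|W_{\mathrm{crit}}\|_{L^1(\cB)}\lessapprox T^{1+m/2}(\theta/h)^{1/2}\lessapprox T^{1+m/2+1/6}.
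\]

The first multiplier satisfies the assumptions of Proposition \ref{prp:expansion}, because $\cC(V_{\eta/\tau})$ does not depend on $\tau$ and $\theta^{-1}\le T$. Substitute $\eta=\tau\omega$, so that $q=1-V_\omega$ no longer involves $\tau$. Up to a negligible error in $L^2$, the function $W_{\mathrm{reg}}$ equals
\[
\tilde W=\frac2{\pi h}\sum_{|k|\le K}\iint e^{i\tau(t+\omega\cdot y)}e^{2ik\Theta}\,\psi(0)\psi(x)\,\gamma(\omega)\varphi(\tau\omega)\chi_1(\tau)\tau^m\dd\tau\dd\omega.
\]
Insert the expressions from Lemma \ref{lem:wkb}(iii), and separate the three possible values of $\Theta_0$. Each summand becomes a linear combination, with coefficients $O(T^C)$, of $O(1)$ integrals as in Lemma \ref{lem:front}. Their variable $v$ consists of $\omega$ and two copies of $\xi$, and their parameter is $\bp=(x,y,k,h,\theta,T)$. The term $2k\Theta_{-1}$ is part of the phase. The only factor of the amplitude with large derivatives is
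\[
\exp\Bigl(2ik\varrho\sum_{j\ge1}\tau^{-j}(\Theta_j/\varrho)\Bigr),
\]
viewed as a function of $\tau$ and of the bounded definable quantities $\Theta_j/\varrho$. By \eqref{eq:Krho} we may take $M=T^{1/3}$.

Therefore, for each $(x,y)$, the function $\tilde W$ is negligible outside a set of times of measure $\lessapprox KT^{1/3}=\theta T$. Now \eqref{eq:thin} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i) in step two]
We must show that $\|W\|_{L^1(\cB)}\lessapprox T^{1+m/2}$. For the last piece this is \eqref{eq:trivial}, so we may assume that $\varphi$ is fixed. We use $H_\eta^\R$ and the formula
\[
F_t\bigl(\sqrt{H_\eta^\R}\bigr)=\frac1{\pi h}\iint e^{is(\tau^2-H_\eta^\R)/h}F_t(\tau)\,\tau\dd\tau\dd s.
\]
Put $\eta=\tau\omega$ and $s=\sigma/\tau$. The potential $V_\omega$ is quadratic; let $a^2$ be its leading coefficient. Mehler's formula reads
\[
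e^{-isH_\eta^\R/h}\delta_0(x)=c\,\Bigl(\frac{\tau a}{h\,|\sin2a\sigma|}\Bigr)^{1/2}e^{i\tau\Sigma(\sigma,x,\omega)/h}.
\]
Here $\Sigma$ is a real rational function of $\sigma,x,\omega,a,\sin2a\sigma$ and $\cos2a\sigma$. The factor $c$ has fixed modulus and is constant on each set $\{k\pi<2a\sigma<(k+1)\pi\}$. The amplitude is integrable over unit intervals of $s$, with integral $O(h^{-1/2})$.

Integration by parts in $\tau$, for fixed $s$ and $\eta$, allows us to insert the cutoff $\zeta(\sigma/(5Th))$. We may also discard the set where $a/|\sin2a\sigma|>T^{N'}$, with $N'$ large. Both errors are negligible, uniformly in $(t,x,y)$. There remain $O(Th)$ values of $k$. On the corresponding sets the phase and the amplitude are definable, with $k$ as a parameter. Lemma \ref{lem:front}, with $M=1$, shows that $W(\cdot,x,y)$ is negligible outside a set of measure $\lessapprox Th$. So \eqref{eq:thin} applies with $\theta=h$.
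\end{proof}

\subsection{Lower bounds}
In step two, Theorem \ref{thm:main}(ii) is a case of \cite[Theorem 1.1(ii)]{MMN}. In higher step it follows from the next result.

\begin{proposition}\label{prp:lower}
Let $\sLap$ be one of the operators (a), (b), (c) of Theorem \ref{thm:manifold}. Then, for all $p\in[1,\infty]$ and all large $T$,
\[
\|\chi(\sqrt\sLap)\cos(T\sqrt\sLap)\|_{p\to p}\gtrsim T^{(m+1/3)|1/p-1/2|}.
\]
\end{proposition}

\begin{proof}
We may assume that $p\le2$ and $\chi(1)\neq0$. Take $\eta_*$ and $[a,b]$ from Lemma \ref{lem:nondeg}. After a small perturbation of $\eta_*$, the polynomial $V_{\eta_*}$ has the largest possible degree and does not have $1$ as a complex critical value. By an affine change of $x$, we may assume that $[a,b]\subset(-1,1)$ is centred at $0$ and that $V_{\eta_*}>1$ on the rest of $[-1,1]$. We keep the notation $V_\eta$ and $\sLap_h$ in the new variable. Then $\sLap_h$ is still conjugate to $\sLap$ for every $h$. Set
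\[
h=T^{-1/3}.
\]

Choose real cutoffs $F$ and $\varphi$ with small supports, such that $F(1)=\varphi(\eta_*)=1$. Let
\[
f=\varphi(D_y)F(\sqrt{\sLap_h})\delta_0,\qquad u_t=F(\sqrt{\sLap_h})\cos(t\sqrt{\sLap_h})f.
\]
By \eqref{eq:hul} and \eqref{eq:delta}, $\|f\|_1\lesssim1$ and $\|f\|_2\lesssim h^{-1/2}$. Hence $\|f\|_p\lesssim h^{-1/p'}$. If $t\in[T,(1+c)T]$ with $c$ small, then $F(T\cdot/t)/\chi$ is bounded in $C_c^\infty$. By homogeneity and \eqref{eq:hul},
\begin{equation}\label{eq:test}
\|u_t\|_p\lesssim h^{-1/p'}\|\chi(\sqrt\sLap)\cos(T\sqrt\sLap)\|_{p\to p}.
\end{equation}

Lemma \ref{lem:confine} and Proposition \ref{prp:expansion} apply, with a small fixed $\theta$ and a single well. Up to a negligible error in $L^2$, the function $(2\pi)^mu_t$ therefore equals
\[
v_t(x,y)=\sum_j\int e^{i\eta\cdot y}\varphi(\eta)F(\tau_j)^2\cos(t\tau_j)\Psi_j(0)\Psi_j(x)\dd\eta,
\]
where $\tau_j=\tau_j(\eta)$ solves $\Theta=\pi j$. Let $B$ be a small interval centred at $0$, and let $\Omega=B\times\R^m$. On $B$ we have $\Psi_j=(h\dot\Theta w/2)^{-1/2}\sin\Theta_a$. We shall prove that
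\begin{alignat}{2}
\|v_t\|_{L^2(\Omega)}&\simeq h^{-1/2}&\qquad&\text{for some }t\in[T,(1+c)T],\label{eq:L2}\\
\|v_t\|_{L^\infty(\Omega)}&\lesssim h^{-1/2}T^{-m/2}&&\text{for all }t\in[T,(1+c)T].\label{eq:Linfty}
\end{alignat}

The upper bound in \eqref{eq:L2} is clear. For the lower bound, apply Plancherel's theorem in $y$, and average in $t$ against a smooth bump function. The $\tau_j$ are $\gtrsim h$ apart and $Th=T^{2/3}$, so the cross terms are negligible. Up to a negligible error, the average is a positive constant times
\[
\int\varphi(\eta)^2\sum_jF(\tau_j)^4\,\Psi_j(0)^2\,\|\Psi_j\|_{L^2(B)}^2\dd\eta.
\]
Here $\|\Psi_j\|_{L^2(B)}\simeq1$. The ratio $\dot\Theta_a(0)/\dot\Theta=\Lambda^{-1}\int_a^0q^{-1/2}+O(h^2)$ stays away from $0$ and $1$. So, of any two consecutive indices $j$, at least one has $|\Psi_j(0)|\gtrsim1$. Since $\gtrsim1/h$ indices contribute, \eqref{eq:L2} follows.

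We turn to \eqref{eq:Linfty}. Define $\mathsf e_0(I,\eta)$ by $S(\mathsf e_0,\eta)=I$, and set $\mathsf e_2=-(S_2/\partial_\tau S)(\mathsf e_0,\eta)$. These functions are homogeneous in $(I,\eta)$ of degrees $1$ and $-1$. By Lemma \ref{lem:dunham},
\[
\tau_j(\eta)=\mathsf e_0(I_j,\eta)+h^2\mathsf e_2(I_j,\eta)+O(h^3),\qquad I_j=\pi h(j-\tfrac12),
\]
where the error is $h^3$ times a smooth function of $(I_j,\eta,h)$.

By Lemma \ref{lem:nondeg}, $\mathsf e_2\neq0$ and the Hessian of $S$ in $(\tau,\eta)$ has rank $m$. The kernel of this Hessian is the radial line, which is transversal to the level sets of $S$ because $S>0$. So its restriction to the tangent space of a level set is nondegenerate. That restriction is $-\partial_\tau S\;\partial_\eta^2\mathsf e_0$, whence $\det\partial_\eta^2\mathsf e_0\neq0$.

Write the sines and the cosine in $v_t$ as exponentials. Since $th^3=O(1)$, on $\Omega$ the function $v_t$ is a sum of eight terms of the form
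\begin{equation}\label{eq:sum}
\sum_j\int e^{\pm it(\Phi(I_j,\eta)+h^2\mathsf e_2(I_j,\eta))}A(I_j,\eta)\dd\eta,\qquad\Phi=\mathsf e_0\pm\frac{\eta\cdot y}t+\frac{\sigma}{th}.
\end{equation}
Here $A$ has small support and is bounded in $C^\infty$, and $\sigma=(\pm\int_a^x\pm\int_a^0)(\mathsf e_0^2-V_\eta)^{1/2}$. The function $\Phi$ is homogeneous of degree $1$ in $(I,\eta)$. Its Hessian in $\eta$ is uniformly nondegenerate, because $th\to\infty$.

Substitute $\eta=I\vartheta$. The phase becomes $\pm tI\bigl(\Phi(1,\vartheta)+\mu\,\mathsf e_2(1,\vartheta)\bigr)$, where $\mu=h^2/I^2$. If $|\partial_\vartheta\Phi(1,\cdot)|\gtrsim1$ on the support of the amplitude, then the integrals are negligible. Otherwise $\Phi(1,\cdot)$ has a unique critical point $\vartheta_0$ nearby, and this point does not depend on $I$. The critical value of $\Phi(1,\cdot)+\mu\,\mathsf e_2(1,\cdot)$ is a smooth function of $\mu$, equal to $\Phi(1,\vartheta_0)+\mu\,\mathsf e_2(1,\vartheta_0)+O(\mu^2)$. Moreover $t\mu^2=O(h)$. By stationary phase \cite[Theorem 7.7.6]{Ho}, the expression \eqref{eq:sum} equals
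\[
T^{-m/2}\sum_je^{\pm ig(j)}\tilde A(I_j)+O(h^{-1}T^{-m/2-1}),\qquad g(j)=t\,\Phi(1,\vartheta_0)I_j+\frac{th^2\mathsf e_2(1,\vartheta_0)}{I_j},
\]
with $\tilde A$ bounded in $C^1$.

As a function of the real variable $j$, the phase satisfies $|g''|\simeq Th^4=h$. By van der Corput's second derivative test \cite[Theorem 2.2]{GK}, the sum of $e^{\pm ig(j)}$ over any $N$ consecutive indices is $O(Nh^{1/2}+h^{-1/2})$. Since $N\lesssim1/h$, summation by parts gives \eqref{eq:Linfty}.

Finally, take $t$ as in \eqref{eq:L2}. Interpolation of \eqref{eq:L2} and \eqref{eq:Linfty} gives $\|v_t\|_{L^{p'}(\Omega)}\lesssim h^{-1/2}T^{-m(1/p-1/2)}$, while $|\int_\Omega u_t\overline{v_t}|\gtrsim1/h$. Hence $\|u_t\|_p\gtrsim h^{-1/2}T^{m(1/p-1/2)}$. By \eqref{eq:test},
\[
\|\chi(\sqrt\sLap)\cos(T\sqrt\sLap)\|_{p\to p}\gtrsim(T^m/h)^{1/p-1/2}=T^{(m+1/3)(1/p-1/2)}.\qedhere
\]
\end{proof}

Since $m+1/3=n-2/3$, the proof of Theorem \ref{thm:main} is complete.

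\subsection{Transplantation}

\begin{proof}[Proof of Theorem \ref{thm:manifold}]
We argue as in \cite[Section 5.4]{MMN}. Let $\sLap_o$ be the nilpotent approximation in question. For every $F\in C_c^\infty((0,\infty))$,
\begin{equation}\label{eq:transplant}
\|F(\sqrt{\sLap_o})\|_{p\to p}\le\liminf_{t\to0^+}\|F(t\sqrt\sLap)\|_{p\to p};
\end{equation}
see \cite[Theorem 5.2]{Ma}. We recall why no group structure is needed here. In privileged coordinates dilated by $t$, the operators $t^2\sLap$ converge to $\sLap_o$ on $C_c^\infty(\R^n)$, which is a core for $\sLap_o$. Their resolvents therefore converge strongly on $L^2(\R^n)$, and so do the operators $F(t\sqrt\sLap)$. Pairing with test functions gives \eqref{eq:transplant}.

Apply \eqref{eq:transplant} with $F(\tau)=\chi(\tau/\lambda)\cos\tau$. If \eqref{eq:MP} holds for all small $t$ and all large $\lambda$, we deduce by homogeneity that
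\[
\|\chi(\sqrt{\sLap_o})\cos(\lambda\sqrt{\sLap_o})\|_{p\to p}\lesssim\lambda^\alpha
\]
for all large $\lambda$. Proposition \ref{prp:lower} then gives $\alpha\ge(n-2/3)|1/p-1/2|$.
\end{proof}

\end{document}
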